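\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
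\newcommand{\id}{\mathrm{id}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\capa}{\operatorname{cap}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\II}{{\rm II}}

\allowdisplaybreaks

\begin{document}

\title[Uniqueness of Bernoulli flows]{Uniqueness of Bernoulli flows on the hyperfinite type $\II_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Connes--St\o rmer Bernoulli shift of the hyperfinite type $\II_1$ factor is the time-one map of a flow, and that this flow is unique up to conjugacy. Its conjugacy class is unchanged by compact perturbations, for instance by composition with a commuting almost periodic flow. These results follow from a local characterization of Bernoulli actions of $\Z$ and $\R$ that involves no Cartan subalgebra. We use it to determine which finitely dependent systems of finite mean entropy are Bernoulli. All Temperley--Lieb shifts are, and so are the canonical shifts of finite depth subfactors. We also show that Ornstein's factor theorem has no noncommutative counterpart: a Bernoulli shift of finite entropy has continuum many pairwise nonconjugate invariant subfactors of full entropy.
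\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{Uniqueness of Bernoulli flows on $R$}

Up to inner perturbations, the dynamics of the hyperfinite type $\II_1$ factor $R$ is now well understood. Connes \cite{Co75} classified its automorphisms up to outer conjugacy. Kawahigashi \cite{Ka89} treated the flows whose Connes spectrum is not full, and Masuda--Tomatsu \cite{MT16} proved that all Rokhlin flows on $R$ are cocycle conjugate. Houdayer--Marrakchi then showed that every outer flow with full Connes spectrum has the Rokhlin property, first in the almost periodic case \cite{HM26a} and then in general \cite{HM26b}. All these flows thus form a single cocycle conjugacy class.

What remains is the finer problem of \emph{conjugacy}, for which ergodic theory suggests two classes of flows where a complete answer can be expected. The first one consists of the ergodic almost periodic flows, which were classified in \cite{OPT80}. The second one should consist of Bernoulli flows. Indeed, Ornstein proved that classical Bernoulli shifts are classified by their entropy \cite{Or70a}, that each of them is the time-one map of a flow which is unique up to conjugacy \cite{Or73, Or74}, and that their nontrivial factors are again Bernoulli \cite{Or70b}.

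Noncommutative Bernoulli shifts go back to Connes--St\o rmer \cite{CS75}. Let $p=(p_1,\dots,p_d)$ be a probability vector with positive entries and $d \geq 2$, and let $\varphi_p$ be the state on $\rM_d(\C)$ with density $\operatorname{diag}(p)$. The centralizer $R_p$ of the product state on $\overline{\bigotimes}_{\Z}(\rM_d(\C),\varphi_p)$ is isomorphic to $R$, and the shift of $R_p$ has entropy $H(p)=-\sum_i p_i \log p_i$. By a \emph{Bernoulli shift}, we mean an automorphism conjugate to one of these or to the shift of $\overline{\bigotimes}_{\Z} R$, which has infinite entropy. A \emph{Bernoulli flow} of entropy $h$ is a flow whose time-one map is a Bernoulli shift of entropy $h$.

Very recently, Nicoara--Popa \cite{NP26} obtained the analogue of the first of Ornstein's three theorems: the shift of $R_p$ only depends on $H(p)$ up to conjugacy. We prove the analogue of the second one and disprove the analogue of the third one.

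\begin{letterthm} \label{main flow}
For every $h \in (0,\infty]$, there is a Bernoulli flow $\alpha : \R \curvearrowright R$ of entropy $h$, and it is unique up to conjugacy. For every $t \neq 0$, the automorphism $\alpha_t$ is a Bernoulli shift of entropy $|t|h$.
\end{letterthm}

The flow is realized as a Bogoliubov flow on an even CAR algebra. The main point is uniqueness, where nothing is assumed about noninteger times. In particular, the flow need not respect any tensor product decomposition or Cartan subalgebra attached to $\alpha_1$. Note that the shift of $\overline{\bigotimes}_{\Z}\rM_2(\C)$ does not even have a square root among locality preserving automorphisms \cite{GNVW12}.

If two flows $\alpha$ and $\beta$ agree at time one, then $t \mapsto \alpha_{-t}\circ\beta_t$ is periodic. Uniqueness is therefore a special case of the following stability theorem.

\begin{letterthm} \label{main perturbation}
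Let $G=\Z$ or $G=\R$ and let $\alpha : G \curvearrowright R$ be a Bernoulli action. Let $\beta : G \curvearrowright R$ be a continuous action such that $\{\alpha_{-t}\circ \beta_t \mid t \in G\}$ is relatively compact in $\Aut(R)$. Then $\beta$ is conjugate to $\alpha$.

In particular, $t \mapsto \alpha_t \circ \sigma_t$ is conjugate to $\alpha$ for every almost periodic action $\sigma$ that commutes with $\alpha$.
\end{letterthm}

We also find that a Bernoulli shift has roots of all orders and that each of these roots is a Bernoulli shift (Corollary \ref{roots}).

\subsection{A local characterization of Bernoulli actions}

Both theorems come from a criterion in the spirit of the definition of hyperfiniteness. Let $G$ be $\Z$ or $\R$. A \emph{$G$-system} $(M,\alpha)$ is a continuous trace preserving action of $G$ on a tracial von Neumann algebra $(M,\tau)$ with separable predual. A \emph{Markov map} is a unital, completely positive and trace preserving map $\Phi$. We write $\Phi^*$ for its $\rL^2$-adjoint and define its \emph{defect} by
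$$\delta_\Phi(x)=\left(\|x\|_2^2-\|\Phi(x)\|_2^2\right)^{1/2}.$$
The symbol $\avg$ denotes the average over a finite set, or over a bounded interval of $G$ with respect to the Haar measure. For $A=\rM_K(\C)$, we put $\rk(A)=K$.

\begin{definition*}
A \emph{chart} of $(M,\alpha)$ is a triple $(L,A,\iota)$, where $L \in G$ is positive, $A$ is a matrix algebra and $\iota : A^{\otimes \Z} \to M$ is a Markov map. We call $L$ the \emph{length} of the chart and write $\iota_k : A \to M$ for the restriction of $\iota$ to the $k$-th copy of $A$. The chart is \emph{tight} if $\{\alpha_{-kL}(\iota_k(a)) \mid k \in \Z\}$ is relatively compact in $\rL^2(M)$ for every $a \in A$. For a compact set $\cK \subset \rL^2(M)$, put
\begin{align*}
\mult(\iota)&=\sup\{\delta_{\iota_k}(a) \mid k \in \Z,\ a \in A,\ \|a\| \leq 1\},\\
\gen(\iota,\cK)^2&=\sup_{k \in \Z}\ \avg_{t \in [kL,(k+1)L)}\ \sup_{x \in \cK}\ \delta_{\iota_k^*}(\alpha_t(x))^2.
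\end{align*}
A \emph{block approximation of rate} $h \in (0,\infty]$ is a sequence of tight charts $(L_n,A_n,\iota^n)$ such that $L_n \to \infty$, $L_n^{-1}\log \rk(A_n) \to h$, $\mult(\iota^n) \to 0$ and $\gen(\iota^n,\cK) \to 0$ for every compact set $\cK$.
\end{definition*}

In words, $M$ almost contains a sequence of commuting matrix algebras, and the $k$-th one almost contains $\alpha_t(x)$ for most $t \in [kL,(k+1)L)$. No equivariance is required from $\iota$. The closest classical notion is the almost block independence of Shields \cite{Sh79}.

\begin{letterthm} \label{main characterization}
A $G$-system is Bernoulli of entropy $h \in (0,\infty]$ if and only if it has a block approximation of rate $h$.
\end{letterthm}

Applied to the shifts of $R_p$ and $R_q$, this contains the conjugacy statement of \cite{NP26}. That statement is due to Nicoara--Popa, whose conjugacy moreover matches the diagonal Cartan subalgebras. Our proof does not use their result and does not recover this refinement.

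There are two steps. In the first one, we turn an equivariant Markov map that is almost multiplicative on a finite set into a nearby periodic map that is almost multiplicative on a much larger set. Here a dimension free form of a lemma of Haagerup \cite{Ha85, Ha89} plays the role that the marriage lemma has in Ornstein's theory. In the second step, which is the heart of the paper, we restore exact equivariance. For this, we prove a stationary form of the Rokhlin property (Proposition \ref{rokhlin}), where the Rokhlin unitary is the phase of a slow Gaussian fluctuation of the system. That fluctuations become classical under a trace is familiar from noncommutative central limit theorems \cite{GVV89}. We decouple this fluctuation from the rest of the system by using Marton's transport inequality \cite{Ma86}.

\subsection{Finitely dependent systems and the factor theorem}

For a finite dimensional tracial algebra $A$, put $H(A)=-\sum_i \tau(e_i)\log \tau(e_i)$, where $(e_i)_i$ is any partition of unity into minimal projections. We call a $\Z$-system $(M,\alpha)$ with $M \neq \C1$ \emph{finitely dependent} if it comes with finite dimensional unital $*$-subalgebras $(A_n)_{n \geq 1}$ and an integer $r \geq 0$ such that:
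\begin{itemize}
\item $A_n \cup \alpha(A_n) \subset A_{n+1}$, and the translates of the algebras $A_n$ generate $M$;
\item for every $n$, the algebras $\alpha^{k(n+r)}(A_n)$, $k \in \Z$, commute and are $\tau$-independent.
\end{itemize}
Its \emph{mean entropy} is $\lim_n H(A_n)/n$.

\begin{letterthm} \label{main dependent}
A finitely dependent system of mean entropy $h<\infty$ is a Bernoulli shift if and only if $H(\cZ(A_n))=o(n)$. In that case, its entropy is $h$.
\end{letterthm}

Pimsner--Popa \cite{PP86} identified the shift on the Jones projections of index larger than $4$ with a Bernoulli shift. By Theorem \ref{main dependent}, it is a Bernoulli shift for the indices in $(1,4]$ as well. Moreover, up to conjugacy, the two-sided canonical shift of a finite depth subfactor only remembers the index (Corollary \ref{subfactors}).

The necessity of the condition in Theorem \ref{main dependent} is proved with a conjugacy invariant that we call the \emph{capacity}. It measures the part of the entropy that is carried by matrix algebras, and it gives our last result.

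\begin{letterthm} \label{main factor}
Let $\alpha \in \Aut(R)$ be a Bernoulli shift of entropy $h<\infty$. For every $c \in (0,h)$, there is an irreducible subfactor $Q_c \subset R$ with $\alpha(Q_c)=Q_c$ such that $\alpha|_{Q_c}$ has entropy $h$ and capacity $c$. These restrictions are pairwise nonconjugate and none of them is a Bernoulli shift.
\end{letterthm}

\section{Preliminaries}

\subsection{Markov maps}

Tensor products and conditional expectations are taken with respect to the given traces. Adjoints, averages, tensor products and ultraproducts of Markov maps are Markov maps. Since $\delta_\Phi(x)=\|(1-\Phi^*\Phi)^{1/2}x\|_2$, the defect is a seminorm on $\rL^2(M)$ dominated by $\|\cdot\|_2$, and
\begin{equation} \label{defect}
\begin{gathered}
\|\Phi^*\Phi(x)-x\|_2 \leq \delta_\Phi(x), \qquad \delta_{\Phi^*}(\Phi(x)) \leq \delta_\Phi(x),\\
\delta_{\Psi\Phi}(x)^2=\delta_\Phi(x)^2+\delta_\Psi(\Phi(x))^2.
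\end{gathered}
\end{equation}
In particular, for every conditional expectation $E$, we have
\begin{equation} \label{component}
\|\Phi(x)-E\Phi(x)\|_2 \leq \delta_{E\Phi}(x).
\end{equation}
The fixed points of $\Phi^*\Phi$ form a von Neumann subalgebra $M_\Phi \subset M$ on which $\Phi$ is multiplicative. By the mean ergodic theorem, the kernel of $\delta_\Phi$ is $\rL^2(M_\Phi)$.

Let $\pi : A \to B$ be a $*$-homomorphism with $\tau \circ \pi \leq \tau$ and put $\varepsilon=1-\tau(\pi(1))$. We complete $\pi$ to the Markov map
$$\widehat\pi(a)=\pi(a)+\varepsilon^{-1}\big(\tau(a)-\tau(\pi(a))\big)(1-\pi(1)),$$
with $\widehat \pi=\pi$ if $\varepsilon=0$. For every contraction $a \in A$, we have
\begin{equation} \label{completion}
\|\widehat\pi(a)-\pi(a)\|_2^2 \leq \varepsilon \quad \text{and} \quad \delta_{\widehat \pi}(a)^2 \leq \varepsilon.
\end{equation}

The letter $\cU$ denotes a nonprincipal ultrafilter on the positive integers. A uniformly square integrable sequence $\xi_n \in \rL^2(M_n)$, for instance one that is bounded in $\rL^4$, defines a vector of $\rL^2(\prod_{\cU} M_n)$.

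\subsection{Almost multiplicative maps into matrix algebras}

The next lemma and its random sum argument are adapted from Haagerup's work on $\delta$-related tuples \cite{Ha85, Ha89}. We need an estimate that does not depend on the number of elements involved.

\begin{lemma} \label{haagerup}
There is a continuous, nondecreasing and concave function $\varpi : \R_+ \to \R_+$ with $\varpi(0)=0$ such that the following holds. Let $\varphi,\psi : M \to A$ be Markov maps into a matrix algebra and let $P$ be a probability measure on the unit ball of $M$. Then some unitary $u \in A$ satisfies
$$\int \|u\varphi(x)u^*-\psi(x)\|_2^2 \, \rd P(x) \leq \varpi\left(\int \big(\delta_\varphi(x)^2+\delta_\psi(x)^2\big) \, \rd P(x)\right).$$
\end{lemma}

\begin{proof}
The left hand side is at most $4$. A bounded function that tends to $0$ at $0$ has a majorant with the properties required from $\varpi$. So it suffices to consider a sequence $(M_n,A_n,\varphi_n,\psi_n,P_n)$ for which the integral on the right tends to $0$, and to find unitaries for which the left hand side tends to $0$ along $\cU$.

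Put $\mathcal A=\prod_{\cU} A_n \subset \mathcal B=\prod_{\cU} \rL^\infty(P_n;A_n)$. Let $a,b \in \mathcal B$ be the classes of the functions $x \mapsto \varphi_n(x)$ and $x \mapsto \psi_n(x)$. Let $\mathcal N$ be the von Neumann algebra of all elements of $\rM_2(\mathcal A)$ that commute with $\operatorname{diag}(a,b)$ and its adjoint. An equivalence $e_{11} \sim e_{22}$ in $\mathcal N$ gives a unitary $u \in \mathcal A$ with $ua=bu$, as wanted. By comparison of center valued traces, it suffices to show that $\tau(p)=\tau(q)$ for every central projection $\operatorname{diag}(p,q)$ of $\mathcal N$. Suppose not. Passing to the complement if necessary, we have $c=\tau(p)-\tau(q)>0$. Lift $p,q$ to projections $p_n,q_n \in A_n$.

Fix $n$ and omit it from the notation. Write the Markov map $\Psi=\psi\varphi^*$ as $\Psi=\sum_i v_i \cdot v_i^*$, with $\sum_i v_i^*v_i=\sum_i v_iv_i^*=1$. Let $g=\sum_i \epsilon_i v_i$, where the $\epsilon_i$ are independent and uniform on the unit circle. Expanding, we get
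$$\mathbb E\|g\|_4^4 \leq 2, \qquad \mathbb E\|(1-q)gp\|_2^2=\tau((1-q)\Psi(p)) \geq \tau(p)-\tau(q).$$
For every contraction $x$, we have $\|\Psi(\varphi(x))-\psi(x)\|_2 \leq \delta_\varphi(x)$, whence
\begin{align*}
\mathbb E\|g\varphi(x)-\psi(x)g\|_2^2&=\|\varphi(x)\|_2^2+\|\psi(x)\|_2^2-2\operatorname{Re}\tau(\psi(x)^*\Psi(\varphi(x)))\\
&\leq \delta_\psi(x)^2+2\delta_\varphi(x).
\end{align*}
The same bound holds with $x^*$ in place of $x$. Thus the expectation of
$$D(g)=\int \big(\|g\varphi(x)-\psi(x)g\|_2^2+\|g\varphi(x)^*-\psi(x)^*g\|_2^2\big) \, \rd P(x)$$
is at most $\varepsilon_n^2$, for some positive numbers $\varepsilon_n \to 0$. For $\cU$-almost every $n$, some value $g_n$ of $g$ therefore satisfies
$$\|(1-q_n)g_np_n\|_2^2-\frac c8 \|g_n\|_4^4-\varepsilon_n^{-1}D(g_n) \geq \frac c2.$$
The first term is at most $\|g_n\|_4^2$. Hence $(g_n)_n$ is bounded in $\rL^4$ and $D(g_n) \to 0$. We obtain $g \in \rL^2(\mathcal A)$ with $ga=bg$, $ga^*=b^*g$ and $(1-q)gp \neq 0$. By polar decomposition, $e_{21}\otimes g$ belongs to $\rL^2(\mathcal N)$. It must then commute with $\operatorname{diag}(p,q)$, that is $gp=qg$. This is a contradiction.
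\end{proof}

\subsection{Resetting a classical variable}

For probability measures $\mu,\mu'$ on a product of $m$ finite sets, with $\mu$ a product measure, Marton's inequality \cite{Ma86} provides a coupling under which the expected proportion of coordinates that disagree is at most $(D(\mu'\|\mu)/2m)^{1/2}$. Here $D$ is the relative entropy. It implies that a classical variable of small entropy can be given a prescribed value without disturbing most tensor factors.

\begin{lemma} \label{reset}
Let $B$ be a finite dimensional tracial algebra and $B^{\otimes m} \subset Q$ a unital trace preserving inclusion. Let $Z \subset Q$ be a finite dimensional unital abelian $*$-subalgebra that commutes with $B^{\otimes m}$. Then there is a Markov map $\kappa : B^{\otimes m}\otimes Z \to Q$ such that $\kappa(x \otimes z)=\kappa(x\otimes 1)z$ and
$$\avg_{0 \leq k<m}\|\kappa(x_k \otimes 1)-x_k\|_2^2 \leq 4\left(\frac{H(Z)}{2m}\right)^{1/2}$$
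whenever each $x_k$ is a contraction in the $k$-th copy of $B$.
\end{lemma}

\begin{proof}
Let $(p_i)_i$ be the minimal central projections of $B$. Those of $B^{\otimes m}$ are the products $p_{\mathbf i}$, and $\mu(\mathbf i)=\tau(p_{\mathbf i})$ is a product measure. For a minimal projection $z \in Z$, put $\mu_z(\mathbf j)=\tau(p_{\mathbf j}z)/\tau(z)$, and let $\pi_z$ be Marton's coupling of $\mu$ and $\mu_z$. The mutual information $\sum_z \tau(z)D(\mu_z\|\mu)$ is at most $H(Z)$.

Define $T_{ij} : Bp_i \to Bp_j$ to be the identity if $i=j$ and the map $x \mapsto \tau(p_i)^{-1}\tau(x)p_j$ otherwise. Omitting the terms with $\mu_z(\mathbf j)=0$, put
$$\kappa(x\otimes z)=z\sum_{\mathbf i,\mathbf j}\frac{\pi_z(\mathbf i,\mathbf j)}{\mu_z(\mathbf j)}\Big(\bigotimes_k T_{i_kj_k}\Big)(xp_{\mathbf i}).$$
This defines a unital completely positive map. It preserves the trace, because $\tau(z\,\cdot)$ restricts to $\tau(z)\mu_z(\mathbf j)$ times the normalized trace on the factor $B^{\otimes m}p_{\mathbf j}$. Finally, $\kappa(x_k\otimes 1)zp_{\mathbf j}$ is a convex combination of contractions in which $x_kzp_{\mathbf j}$ has weight $\pi_z(i_k=j_k \mid \mathbf j)$. Hence
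$$\|\kappa(x_k\otimes 1)-x_k\|_2^2 \leq 4\sum_z\tau(z)\pi_z(i_k \neq j_k).$$
Average over $k$ and use the concavity of the square root.
\end{proof}

\section{Operations on charts}

For a single vector, we write $\gen(\iota,x)$ instead of $\gen(\iota,\{x\})$. This is a seminorm dominated by $\|x\|_2$. If $\cK$ lies within $\varepsilon$ of a finite set $F$, then $\gen(\iota,\cK) \leq \varepsilon+\sum_{x \in F}\gen(\iota,x)$. So the last condition in the definition of a block approximation only needs to be checked on the vectors of a total subset of $\rL^2(M)$. Note also that a system with a block approximation has $M \neq \C1$, since the rate is positive and $\mult(\iota^n) \to 0$.

\begin{lemma} \label{permanence}
Let $(M,\alpha)$ be a $G$-system.
\begin{enumerate}[\rm (1)]
\item Let $s \in G$ be positive. If the $\Z$-system generated by $\alpha_s$ has a block approximation of rate $h$, then $\alpha$ has one of rate $h/s$.
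\item Let $(M,\beta)$ be a $G$-system such that the automorphisms $\sigma_t=\alpha_{-t}\circ\beta_t$ stay in a compact subset of $\Aut(M,\tau)$. Then every block approximation of $\alpha$ is a block approximation of $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A tight chart of length $L$ for $\alpha_s$ is a tight chart of length $sL$ for $\alpha$. The quantity $\gen(\iota,\cK)$ for $\alpha$ is bounded by the same quantity for $\alpha_s$ and the compact set $\{\alpha_u(x) \mid x \in \cK,\ 0 \leq u \leq s\}$.

(2) Tightness is preserved because $\beta_{-kL}=\sigma_{kL}^{-1}\circ\alpha_{-kL}$. The quantity $\gen(\iota,\cK)$ for $\beta$ is bounded by the same quantity for $\alpha$ and the closure of $\bigcup_t \sigma_t(\cK)$, which is compact.
\end{proof}

\subsection{Regrouping}

Let $(L,A,\iota)$ be a chart, let $\ell \in G$ and let $m$ be an integer with $1 \leq m \leq \ell/L-1$. For every $k \in \Z$, choose a set $I_k$ of $m$ consecutive integers $j$ such that $[jL,(j+1)L) \subset [k\ell,(k+1)\ell)$. Restricting $\iota$ to $\bigotimes_k A^{\otimes I_k}$, we get a chart $(\ell,A^{\otimes m},\upsilon)$. Since $\delta_{\upsilon_k^*} \leq \delta_{\iota_j^*}$ for $j \in I_k$, every compact set $\cK$ of contractions satisfies
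\begin{equation} \label{regroup}
\gen(\upsilon,\cK)^2 \leq \gen(\iota,\cK)^2+1-mL/\ell.
\end{equation}

Let $S$ be the shift of $A^{\otimes \Z}$ that sends the $k$-th copy of $A$ to the $(k+1)$-th one. We say that a chart $(L,A,\iota)$ is \emph{periodic} if $\iota \circ S=\alpha_L\circ\iota$. Periodic charts are easy to obtain if we give up all control on $\mult$.

\begin{lemma} \label{periodic charts}
Suppose that $(M,\alpha)$ has a block approximation. Let $\cK$ be a compact set of contractions and $\varepsilon>0$. For every large enough $\ell \in G$, there is a periodic chart $\iota$ of length $\ell$ with $\gen(\iota,\cK)<\varepsilon$.
\end{lemma}

\begin{proof}
Let $\eta>0$. By \eqref{regroup}, for every large $\ell$ there is a chart $(\ell,B,\upsilon)$ with $\gen(\upsilon,\cK) \leq \eta$. Consider the set of all Markov maps $\iota : B^{\otimes \Z} \to M$ such that
$$\avg_{t \in [0,\ell)}\ \sup_{x \in \cK}\|\iota_0\upsilon_0^*(\alpha_t(x))-\alpha_t(x)\|_2 \leq 2\eta.$$
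It is convex, and compact for the weak topology of operators between the $\rL^2$-spaces. Put $\chi=\upsilon\circ\bigotimes_k(\upsilon_k^*\alpha_{k\ell}\upsilon_0)$. The restriction of $\alpha_{-n\ell}\chi S^n$ to the zeroth copy of $B$ is $\alpha_{-n\ell}\upsilon_n\upsilon_n^*\alpha_{n\ell}\upsilon_0$. By \eqref{defect}, all the maps $\alpha_{-n\ell}\chi S^n$ thus belong to our set. So does any limit point $\iota$ of their Ces\`aro means, and $\iota$ is periodic.

If $y$ is a contraction and $e=\|\iota_0\upsilon_0^*(y)-y\|_2$, then pairing with $y$ gives $\|\iota_0^*(y)\|_2 \geq \|y\|_2-e$, so that $\delta_{\iota_0^*}(y)^2 \leq 2e$. Hence $\gen(\iota,\cK)^2 \leq 4\eta$.
\end{proof}

\subsection{Gluing}

Let $\iota$ and $\iota'$ be periodic charts of the same length $\ell$ for two $G$-systems $(M,\alpha)$ and $(N,\beta)$. Any sequence $(\theta^k)_{k \in \Z}$ of Markov maps from $M$ to $N$ can be glued into the Markov map
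$$\Theta[(\theta^k)_k]=\iota'\circ\bigotimes_{k \in \Z}\big((\iota'_0)^*\theta^k\iota_0\big)\circ\iota^*.$$
Periodicity gives
\begin{equation} \label{glue shift}
\beta_{-\ell}\circ\Theta[(\theta^k)_k]\circ\alpha_\ell=\Theta[(\theta^{k+1})_k].
\end{equation}
By \eqref{component}, $\iota^*(x)$ is within $\delta_{\iota_0^*}(x)$ of the element $\iota_0^*(x)$ of the zeroth tensor factor. Applying \eqref{defect} twice, we get
\begin{equation} \label{glue}
\|\Theta[(\theta^k)_k](x)-\theta^0(x)\|_2 \leq 2\delta_{\iota_0^*}(x)+\delta_{(\iota'_0)^*}(\theta^0(x)).
\end{equation}

\section{A stationary Rokhlin property}

This section provides the tool that turns periodic maps into equivariant ones. For a probability measure preserving action $G \curvearrowright \Omega$, we let $G$ act on $\rL^\infty(\Omega)$ by $\gamma_t(F)(\omega)=F(t\omega)$.

\begin{proposition} \label{rokhlin}
Let $(N,\beta)$ be a $G$-system with a block approximation and let $\lambda_0 \in \R$. There are probability measure preserving actions $G \curvearrowright \Omega_n$, unitaries $z_n \in \rL^\infty(\Omega_n)$ and equivariant Markov maps $\rho_n : N \ovt \rL^\infty(\Omega_n) \to N$ such that:
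\begin{enumerate}[\rm (1)]
\item $\|\rho_n(y\otimes 1)-y\|_2 \to 0$ for every $y \in N$;
\item $\delta_{\rho_n}(1 \otimes z_n) \to 0$;
\item the law of $z_n$ tends to the uniform law on the circle, and $\|\gamma_t(z_n)-e^{\ri\lambda_0t}z_n\|_2 \to 0$ uniformly for $t$ in compact sets.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: choice of a frequency.} Let $(\ell,A,\iota)$ be a periodic chart and $\mathcal H=\rL^2(A)\ominus\C1$. Define
$$V : \rL^2(N)\ominus \C1 \to \rL^2(G;\mathcal H), \qquad (V\xi)(t)=\ell^{-1/2}\iota_0^*(\beta_t(\xi)).$$
The copies of $\mathcal H$ in $\rL^2(A^{\otimes\Z})$ are orthogonal and $\|V\xi\|^2=\avg_{t \in [0,\ell)}\sum_k\|\iota_k^*(\beta_t(\xi))\|_2^2$. Hence
$$\|\xi\|_2^2-\gen(\iota,\xi)^2 \leq \|V\xi\|^2 \leq \|\xi\|_2^2.$$
Moreover, $V$ intertwines $\beta$ with the translation action. In particular, it vanishes on vectors with singular spectral measure. By Lemma \ref{periodic charts}, $\gen(\iota,\xi)$ can be made arbitrarily small, so $\beta$ has absolutely continuous spectrum on $\rL^2(N)\ominus\C1 \neq \{0\}$. Thus $\beta$ is ergodic and its spectrum is a closed subgroup of $\widehat G$ \cite{St74}. This subgroup has positive measure and $\widehat G$ is connected, so it is all of $\widehat G$.

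Fix $\varepsilon \in (0,1)$ and a finite set $F \subset N$ of contractions. We view $\lambda \in \R$ as the character $t \mapsto e^{\ri\lambda t}$. Take a unit vector $\xi \perp 1$ with spectrum in $\Sigma=(\lambda_0-\varepsilon,\lambda_0+\varepsilon)$. Choose the periodic chart so that $\gen(\iota,F)<\varepsilon$ and $\|V\xi\|^2>1-\varepsilon$. The operator $VV^*$ is a Fourier multiplier, with symbol $0 \leq W(\lambda) \leq 1$ acting on $\mathcal H$. Since $\|V^*V\xi\|_2 \geq \|V\xi\|^2$, we have $\|W(\lambda)\|>1-\varepsilon$ on a nonnull subset of $\Sigma$. By separability, there is a unit vector $f \in \mathcal H$ such that $\langle W(\lambda)f,f\rangle>1-\varepsilon$ on a nonnull subset of $\Sigma$. In this subset, choose a Lebesgue point $\lambda \notin \pi\Q$ of the function $\langle W(\cdot)f,f\rangle$. Put $\phi_T(t)=T^{-1/2}e^{\ri\lambda t}1_{[0,T)}(t)$. By the Fej\'er--Lebesgue theorem,
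\begin{equation} \label{fejer}
\|V^*(\phi_T\otimes f)\|_2>1-\varepsilon \quad \text{for all large } T \in G.
\end{equation}
Let $f_k$ be the copy of $f$ in the $k$-th tensor factor. We have $V^*(\phi_T\otimes f)=\ell^{-1/2}\int_G\phi_T(t)\beta_{-t}(\iota_0(f))\,\rd t$, which we rewrite as
\begin{equation} \label{adjoint}
V^*(\phi_T\otimes f)=\avg_{t \in [0,\ell)}\beta_{-t}\iota(\zeta^0(t)), \qquad \zeta^0(t)=\ell^{1/2}\sum_k\phi_T(t-k\ell)f_k.
\end{equation}
The function being averaged is $\ell$-periodic.

\textbf{Step 2: the fluctuation is almost classical.} For $r \geq 1$, put
$$X=r^{-1/2}\sum_{0 \leq k<r}e^{-\ri\lambda k\ell}f_k \in A^{\otimes r}.$$
As $r \to \infty$, the element $X$ stays bounded in $\rL^4$. The commutator $[X,X^*]=r^{-1}\sum_k[f,f^*]_k$ is a sum of orthogonal terms, so $\|[X,X^*]\|_2 \to 0$. Also $\|[X,a]\|$ and $\|[X^*,a]\|$ are at most $2\|f\|r^{-1/2}$ if $a$ is a contraction in a single tensor factor. Recall that $\|[e^{\ri b},c]\|_2 \leq \|[b,c]\|_2$ for selfadjoint $b$. It follows that in $\prod_{\cU}A^{\otimes r}$, the unitary groups generated by $\operatorname{Re}X$ and $\operatorname{Im}X$ generate an abelian von Neumann algebra $\mathcal D$, which commutes with every sequence of such contractions $a$. The sequence $X$ defines a vector of $\rL^2(\mathcal D)$. We approximate it by a simple function and lift the corresponding partition of unity. This gives an integer $r$ and an abelian subalgebra $D \subset A^{\otimes r}$ such that, with $B=D'\cap A^{\otimes r}$,
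$$\|X-E_D(X)\|_2<\varepsilon \quad \text{and} \quad \|a-E_B(a)\|_2<\varepsilon$$
for every contraction $a$ lying in a single tensor factor.

The elements $m^{-1/2}\sum_{0 \leq j<m}e^{-\ri\lambda jr\ell}E_D(X)_j$ of $D^{\otimes m}$ are bounded in $\rL^4$, uniformly in $m$. Each of them is thus within $\varepsilon$ of its conditional expectation $Y$ onto some subalgebra $Z \subset D^{\otimes m}$ whose dimension is bounded independently of $m$. Then $\tau(Y)=0$, $\|Y\|_2 \leq 1$ and
\begin{equation} \label{Y}
\Big\|Y-(mr)^{-1/2}\sum_{0 \leq k<mr}e^{-\ri\lambda k\ell}f_k\Big\|_2<2\varepsilon.
\end{equation}
Apply Lemma \ref{reset} to $Z \subset \cZ(B^{\otimes m})$ and precompose with $E_{B^{\otimes m}}\otimes\id$. Fixing $m$ large enough, we get a Markov map $\kappa : A^{\otimes mr}\otimes Z \to A^{\otimes mr}$ such that $\kappa(1\otimes z)=z$ for $z \in Z$ and
\begin{equation} \label{kappa}
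\avg_{0 \leq k<mr}\|\kappa(a_k\otimes 1)-a_k\|_2<2\varepsilon \quad \text{for every contraction } a \in A.
\end{equation}

\textbf{Step 3: the map $\rho$.} Put $L=mr\ell$ and identify $A^{\otimes\Z}$ with $(A^{\otimes mr})^{\otimes\Z} \supset Z^{\otimes\Z}$. The Markov map
$$\rho^0=\iota\circ\kappa^{\otimes\Z}\circ(\iota^*\otimes\id) : N\ovt Z^{\otimes\Z} \to N$$
intertwines $\beta_L\otimes S_Z$ with $\beta_L$, where $S_Z$ is the shift of $Z^{\otimes\Z}$. Let $\Omega$ be the suspension of $S_Z$ with height $L$. Thus $\rL^\infty(\Omega)$ consists of the bounded measurable functions $\zeta : G \to Z^{\otimes\Z}$ with $\zeta(t+L)=S_Z(\zeta(t))$, and $\gamma_s(\zeta)(t)=\zeta(t+s)$. Define
$$\rho(y\otimes\zeta)=\avg_{t \in [0,L)}\beta_{-t}\rho^0(\beta_t(y)\otimes\zeta(t)).$$
This is a Markov map. It is equivariant because the integrand is $L$-periodic.

Take $y \in F$ and write $t \in [0,L)$ as $t=u+k\ell$ with $u \in [0,\ell)$. Put $a=\iota_0^*(\beta_u(y))$. By \eqref{component} and \eqref{defect},
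$$\|\rho^0(\beta_t(y)\otimes 1)-\beta_t(y)\|_2 \leq 2\delta_{\iota_0^*}(\beta_u(y))+\|\kappa(a_k\otimes 1)-a_k\|_2.$$
Averaging and using \eqref{kappa}, we get $\|\rho(y\otimes 1)-y\|_2<4\varepsilon$.

\textbf{Step 4: the phase.} Let $T$ be a large multiple of $L$ and define $\zeta \in \rL^\infty(\Omega)$ by
$$\zeta(t)=L^{1/2}\sum_j\phi_T(t-jL)Y_j.$$
The $Y_j$ are independent and centered. Hence $\|\zeta\|_2=\|Y\|_2 \leq 1$ and
\begin{equation} \label{eigen}
\|\gamma_s(\zeta)-e^{\ri\lambda s}\zeta\|_2 \leq \|\phi_T(\cdot+s)-e^{\ri\lambda s}\phi_T\| \leq (2|s|/T)^{1/2}.
\end{equation}
If we replace $Y$ by the sum appearing in \eqref{Y}, then $\zeta(t)$ moves by at most $2\varepsilon$ and becomes $(\ell/T)^{1/2}\sum_k e^{\ri\lambda(t-k\ell)}f_k$, where $k$ runs over an interval. This sum differs from $\zeta^0(t)$ by at most $2mr$ terms. So $\|\zeta(t)-\zeta^0(t)\|_2 \leq 2\varepsilon+(2L/T)^{1/2}$. Since $\rho(1\otimes\zeta)=\avg_{t \in [0,L)}\beta_{-t}\iota(\zeta(t))$, it follows from \eqref{fejer} and \eqref{adjoint} that $\|\rho(1\otimes\zeta)\|_2>1-4\varepsilon$ for large $T$.

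For $t \in [0,L)$, we have $\zeta(t)=e^{\ri\lambda t}(L/T)^{1/2}\sum_{-T/L<j \leq 0}e^{-\ri\lambda jL}Y_j$, and $e^{2\ri\lambda L} \neq 1$. By the central limit theorem, as $T \to \infty$ the law of $\zeta$ tends to the rotation invariant complex Gaussian law of variance $\|Y\|_2^2$.

Now let $\varepsilon \to 0$, let $F$ increase to a dense subset of the unit ball and choose $T$ large enough each time. We obtain $(\Omega_n,\rho_n,\zeta_n)$ such that (1) holds, $\delta_{\rho_n}(1\otimes\zeta_n) \to 0$, $\|\zeta_n\|_2 \to 1$ and $\zeta_n$ tends in law to a standard complex Gaussian. In particular, $(\zeta_n)_n$ is uniformly square integrable. Put $z_n=\zeta_n/|\zeta_n|$, with $z_n=1$ where $\zeta_n=0$. The Gaussian law is rotation invariant and has no atom at $0$, so \eqref{eigen} gives (3). For every $\cU$, the vector $(1\otimes\zeta_n)_n$ is in the kernel of the defect of $\prod_{\cU}\rho_n$. This kernel is the $\rL^2$-space of a von Neumann subalgebra, so it also contains the polar part $(1\otimes z_n)_n$. This proves (2).
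\end{proof}

\begin{remark}
The sequence $(\rho_n(1\otimes z_n))_n$ defines an equicontinuous eigenunitary of frequency $\lambda_0$ in $N'\cap N^{\cU}$. So Bernoulli flows have the Rokhlin property, and by \cite{MT16} they all lie in the cocycle conjugacy class studied in \cite{HM26a, HM26b}.
\end{remark}

\section{The isomorphism theorem}

We now come to the result from which Theorems \ref{main flow}, \ref{main perturbation} and \ref{main characterization} will be derived.

\begin{theorem} \label{isomorphism}
Two $G$-systems that have block approximations of the same rate $h \in (0,\infty]$ are conjugate.
\end{theorem}

In this section, $(M,\alpha)$ and $(N,\beta)$ are two such systems. A periodic Markov map can be made equivariant by averaging its translates, but this destroys multiplicativity. The next proposition achieves equivariance with an arbitrarily small loss of norm.

\begin{proposition} \label{stationary}
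Let $P \in G$ be positive and let $\theta : M \to N$ be a Markov map with $\theta\circ\alpha_P=\beta_P\circ\theta$. Put $\theta_t=\beta_{-t}\circ\theta\circ\alpha_t$. Given $\varepsilon>0$ and finitely many pairs of contractions $(x,y) \in M\times N$, there is an equivariant Markov map $\Phi : M \to N$ such that for each of these pairs,
$$\Big|\, \|\Phi(x)-y\|_2^2-\avg_{t \in [0,P)}\|\theta_t(x)-y\|_2^2 \,\Big|<\varepsilon.$$
\end{proposition}

\begin{proof}
If $G=\Z$, put $\theta_s=\theta_{\lfloor s\rfloor}$ for $s \in \R$. In both cases, $s \mapsto \theta_s(x)$ is a piecewise continuous function on $\R/P\Z$ with compact range $\cK_x$, and $\theta_{s+t}=\beta_{-t}\theta_s\alpha_t$ for $t \in G$. Apply Proposition \ref{rokhlin} with $\lambda_0=2\pi/P$ and write $z_n=\exp(2\pi\ri s_n/P)$, where $s_n : \Omega_n \to \R/P\Z$. Let $\xi_n \in N\ovt\rL^\infty(\Omega_n)$ be the function $\omega \mapsto \theta_{s_n(\omega)}(x)$.

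The bounded sequences along which $\delta_{\rho_n}$ tends to $0$ form a $*$-algebra, as one sees in the ultraproducts. So $\delta_{\rho_n}(\sum_j y_j\otimes z_n^j) \to 0$ for every finite sum with coefficients $y_j \in N$. The law of $s_n$ is asymptotically uniform, and we can approximate $s \mapsto \theta_s(x)-y$ in mean square by trigonometric polynomials. Thus $\delta_{\rho_n}(\xi_n-y\otimes 1) \to 0$ and
\begin{equation} \label{norm limit}
\lim_n\|\rho_n(\xi_n)-y\|_2^2=\lim_n\|\xi_n-y\otimes 1\|_2^2=\avg_{t \in [0,P)}\|\theta_t(x)-y\|_2^2.
\end{equation}

It remains to approximate $x \mapsto \xi_n$ by an equivariant map. Let $\eta>0$. By Lemma \ref{periodic charts}, there are periodic charts $\iota$ of $M$ and $\iota'$ of $N$, of the same length $\ell$, with $\gen(\iota,x)<\eta$ and $\gen(\iota',\cK_x)<\eta$ for the given elements $x$. For $\omega \in \Omega_n$, put
$$\Theta^0_\omega=\Theta[(\theta_{s_n((k\ell)\omega)})_k], \qquad \Theta_\omega=\avg_{t \in [0,\ell)}\beta_{-t}\circ\Theta^0_{(-t)\omega}\circ\alpha_t.$$
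By \eqref{glue shift}, we have $\beta_{-\ell}\Theta^0_\omega\alpha_\ell=\Theta^0_{\ell\omega}$. Hence the integrand is $\ell$-periodic and $\beta_{-t}\Theta_\omega\alpha_t=\Theta_{t\omega}$ for all $t \in G$. This means that $\Theta^n(x)(\omega)=\Theta_\omega(x)$ defines an equivariant Markov map $\Theta^n : M \to N\ovt\rL^\infty(\Omega_n)$.

Apply \eqref{glue} to $\alpha_t(x)$ and use $\theta_s\alpha_t=\beta_t\theta_{s+t}$. After averaging over $t$, we find
$$\|\Theta_\omega(x)-\theta_{s_n(\omega)}(x)\|_2 \leq 3\eta+2\avg_{t \in [0,\ell)}\|\theta_{s_n((-t)\omega)+t}(x)-\theta_{s_n(\omega)}(x)\|_2.$$
By Proposition \ref{rokhlin}(3), the last term tends to $0$ in $\rL^2(\Omega_n)$. So $\limsup_n\|\Theta^n(x)-\xi_n\|_2 \leq 3\eta$. In view of \eqref{norm limit}, we can take $\Phi=\rho_n\circ\Theta^n$ with $\eta$ small and $n$ large.
\end{proof}

The equality of the rates enters only in the following improvement step.

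\begin{proposition} \label{improvement}
Let $\Phi : M \to N$ be an equivariant Markov map. Let $F$ and $E$ be nonempty finite sets of contractions in $M$ and put $D=\avg_{x \in F}\delta_\Phi(x)^2$. For every $\varepsilon>0$, there is an equivariant Markov map $\Phi' : M \to N$ such that
$$\max_{x \in E}\delta_{\Phi'}(x)<\varepsilon \quad \text{and} \quad \avg_{x \in F}\|\Phi'(x)-\Phi(x)\|_2^2<\varpi(D)+\varepsilon.$$
\end{proposition}

\begin{proof}
We may assume that $F \subset E$. Let $\eta \in (0,1)$. Choose a chart $(L,A,\iota)$ of $M$ with $\gen(\iota,E)^2<\eta$ and $(1-\eta)L^{-1}\log\rk(A)<h$. Next, let $(\ell,B,\iota')$ be a term of the block approximation of $N$. Put $m=\lfloor(1-\eta)\ell/L\rfloor$ and regroup $\iota$ into a chart $(\ell,A^{\otimes m},\upsilon)$. Along the block approximation, $\rk(A)^m/\rk(B)$ tends to $0$, so $A^{\otimes m}$ embeds into $B$ with support of trace tending to $1$. Let $\kappa : A^{\otimes m} \to B$ be the completion of this embedding and consider the Markov maps
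$$\varphi_k=\kappa\circ\upsilon_k^* : M \to B, \qquad \psi_k=(\iota'_k)^*\circ\Phi : M \to B.$$
Write $J_k=[k\ell,(k+1)\ell)$. By \eqref{regroup} and \eqref{completion}, we can fix $(\ell,B,\iota')$ so that
$$\mult(\iota')^2<\eta, \qquad \gen(\iota',\Phi(E))^2<\eta, \qquad \avg_{t \in J_k}\delta_{\varphi_k}(\alpha_t(x))^2<4\eta$$
for all $k \in \Z$ and $x \in E$. Since $\Phi$ is equivariant, \eqref{defect} gives $\avg_{t \in J_k}\delta_{\psi_k}(\alpha_t(x))^2 \leq \delta_\Phi(x)^2+\eta$. Lemma \ref{haagerup} provides unitaries $u_k \in B$ such that
$$\avg_{x \in F}\ \avg_{t \in J_k}\|u_k\varphi_k(\alpha_t(x))u_k^*-\psi_k(\alpha_t(x))\|_2^2 \leq \varpi(D+5\eta).$$

For $x \in E$ and $t \in J_k$, put $y_t(x)=\beta_{-t}\iota'_k(u_k\varphi_k(\alpha_t(x))u_k^*)$. Since $\iota'$ is tight, these contractions all lie in one compact set $\cK$ of contractions. By \eqref{defect}, we have for every $k$
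\begin{align}
\avg_{t \in J_k}\|y_t(x)\|_2^2 &\geq \|x\|_2^2-5\eta \qquad (x \in E), \label{y norm}\\
\Big(\avg_{x \in F}\ \avg_{t \in J_k}\|y_t(x)-\Phi(x)\|_2^2\Big)^{1/2} &\leq \varpi(D+5\eta)^{1/2}+\eta^{1/2}. \label{y close}
\end{align}
Consider the Markov map $\chi=\iota'\circ\bigotimes_k(\Ad(u_k)\circ\kappa)\circ\upsilon^*$ from $M$ to $N$. By \eqref{component},
$$\|\chi(\alpha_t(x))-\beta_t(y_t(x))\|_2 \leq \delta_{\varphi_k}(\alpha_t(x)) \qquad (t \in J_k).$$

We make $\chi$ periodic by repeating a long piece of it. By Lemma \ref{periodic charts}, there are a multiple $P$ of $\ell$ and periodic charts of length $P$ for $M$ and $N$ whose values of $\gen$ on $E$ and on $\cK$, respectively, are less than $\eta^{1/2}$. Use them to glue the constant sequence $(\chi)_k$ into a Markov map $\theta$. By \eqref{glue shift}, we have $\theta\circ\alpha_P=\beta_P\circ\theta$. By \eqref{glue} and the last displayed inequality, every $x \in E$ satisfies
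$$\Big(\avg_{t \in [0,P)}\|\theta_t(x)-y_t(x)\|_2^2\Big)^{1/2} \leq 3\eta^{1/2}+2(4\eta)^{1/2}=7\eta^{1/2}.$$
Finally, apply Proposition \ref{stationary} to $\theta$ and to the pairs $(x,0)$ and $(x,\Phi(x))$ for $x \in E$. By \eqref{y norm} and \eqref{y close}, the resulting map has the required properties if $\eta$ and the error in that proposition are small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isomorphism}]
We use an approximate intertwining in the sense of Elliott \cite{El93}. Put $M_n=M$ for even $n$ and $M_n=N$ for odd $n$. Fix $\|\cdot\|_2$-dense sequences in the two unit balls. We construct finite sets $F_n \subset M_n$ of contractions, numbers $0<\varepsilon_n \leq 2^{-n}$ with $|F_n|\varpi(\varepsilon_n^2)<4^{-n}$, and equivariant Markov maps $\Phi_n : M_n \to M_{n+1}$ with $\delta_{\Phi_n}<\varepsilon_n$ on $F_n$.

Start with $F_{-1}=\emptyset$, $F_0=\{1\}$ and $\Phi_0=\tau(\cdot)1$. Given the data at stage $n$, let $F_{n+1}$ consist of $\Phi_n(F_n)$, $F_{n-1}$ and the first $n$ terms of the dense sequence of $M_{n+1}$, and choose $\varepsilon_{n+1}$. By \eqref{defect}, we have $\delta_{\Phi_n^*}<\varepsilon_n$ on $\Phi_n(F_n)$. Proposition \ref{improvement}, applied to $\Phi_n^*$, gives $\Phi_{n+1}$ such that $\delta_{\Phi_{n+1}}<\varepsilon_{n+1}$ on $F_{n+1}$ and $\Phi_{n+1}$ is within $2^{-n}$ of $\Phi_n^*$ on $\Phi_n(F_n)$. Therefore
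$$\|\Phi_{n+1}\Phi_n(x)-x\|_2<2^{1-n} \qquad (x \in F_n).$$
For $x \in F_n$, we deduce that
$$\|\Phi_{n+2}(x)-\Phi_n(x)\|_2 \leq \|x-\Phi_{n+1}\Phi_n(x)\|_2+\|\Phi_{n+2}\Phi_{n+1}\Phi_n(x)-\Phi_n(x)\|_2<2^{2-n}.$$
Hence $(\Phi_{2n})_n$ and $(\Phi_{2n+1})_n$ converge pointwise in $\|\cdot\|_2$ to equivariant Markov maps that are inverse to each other. Their defects vanish, so they are $*$-isomorphisms.
\end{proof}

\section{Block approximations of finitely dependent systems}

Let $(M,\alpha)$ be a finitely dependent system. For $n \geq m(\ell+r)$, the algebra $A_n$ contains a copy of $A_\ell^{\otimes m}$ whose $k$-th factor is $\alpha^{k(\ell+r)}(A_\ell)$. Since $H$ increases under inclusions, the mean entropy exists and equals $h=\sup_\ell H(A_\ell)/(\ell+r) \in (0,\infty]$.

\begin{proposition} \label{dependent}
If $H(\cZ(A_n))=o(n)$, then $(M,\alpha)$ has a block approximation of rate $h$.
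\end{proposition}

\begin{proof}
The idea is that the local elements look alike in most simple summands of $A_n$, so that they almost lie in one diagonally embedded matrix algebra.

Fix $w \geq 1$, a finite set $F$ of contractions in $\alpha^{-w}(A_{2w})$, a number $\eta \in (0,1/2)$ and an integer $\ell>2w$ such that $B=A_\ell$ has entropy $b=H(B)>0$. For large $m$, put
$$n=m(\ell+r), \qquad m'=\lfloor(1-2\eta)m\rfloor, \qquad K=\lfloor e^{(1-\eta)mb}\rfloor, \qquad Z=\cZ(A_n).$$
The notation $o(1)$ refers to $m \to \infty$. By the law of large numbers, there is a central projection $p \in B^{\otimes m}$ of trace $1-o(1)$ under which all minimal projections of $B^{\otimes m}$ have trace $e^{-m(b+o(1))}$. The same holds with $m'$ in place of $m$.

Represent each simple summand of $B^{\otimes m'}$ in $\rM_K(\C)$ with multiplicity $\lfloor K\tau(e)\rfloor$, where $e$ is a minimal projection of that summand. This homomorphism does not increase the trace and its support has trace $1-o(1)$. Complete it and precompose with the conditional expectation onto the first $m'$ factors. We get a Markov map $\varphi : B^{\otimes m} \to \rM_K(\C)$ whose defect is $o(1)$, uniformly on the contractions of $B^{\otimes m'}$.

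For a minimal projection $z \in Z$, let $d_z=\rk(zA_n)$. Call $z$ \emph{good} if $zp \neq 0$ and $\tau(z) \geq e^{-\eta mb/2}$. Since $H(Z)=o(m)$, Markov's inequality shows that the good projections have total trace $1-o(1)$. If $z$ is good, then $ze \neq 0$ for some minimal projection $e \leq p$ of $B^{\otimes m}$, so that $\tau(z)/d_z \leq \tau(e)$. Hence $K/d_z=o(1)$, uniformly over good $z$. For each good $z$, choose an embedding $\pi_z : \rM_K(\C) \to zA_n$ whose support has normalized trace at least $1-K/d_z$.

Let $I$ be the set of all $t=k(\ell+r)+j$ with $0 \leq k<m'$ and $w \leq j \leq \ell-w$. For such a $t$, the set $\alpha^t(F)$ lies in the $k$-th copy of $B$. Let $P$ be the law of $\alpha^t(x)$ when $(t,x)$ is uniform in $I\times F$. Let $\kappa : B^{\otimes m}\otimes Z \to A_n$ be given by Lemma \ref{reset}. Then $\int\|\kappa(y\otimes 1)-y\|_2^2\,\rd P(y)=o(1)$. The maps $\psi_z=\kappa(\,\cdot\otimes z)$ are Markov maps into $zA_n$ with its normalized trace, and
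$$\sum_z\tau(z)\int\delta_{\psi_z}(y)^2\,\rd P(y)=\int\delta_\kappa(y\otimes 1)^2\,\rd P(y)=o(1).$$
For each good $z$, apply Lemma \ref{haagerup} to $\widehat\pi_z\circ\varphi$ and $\psi_z$ to get a unitary $u_z \in zA_n$. Define the homomorphism $\pi=\sum_{z \text{ good}}\Ad(u_z)\circ\pi_z : \rM_K(\C) \to A_n$. Its support has trace $1-o(1)$. By \eqref{completion} and the concavity of $\varpi$, we have
$$\int\|\widehat\pi(\varphi(y))-y\|_2^2\,\rd P(y)=o(1).$$
By \eqref{defect} and \eqref{completion}, this implies $\int\delta_{\widehat\pi^*}(y)^2\,\rd P(y)=o(1)$.

Put $L=n+r$. The algebras $\alpha^{kL}(A_n)$ generate a copy of $A_n^{\otimes\Z}$, so $\iota=\widehat\pi^{\otimes\Z}$ is a periodic, hence tight, chart of length $L$. It satisfies $\mult(\iota)=o(1)$ and
$$\gen(\iota,F)^2 \leq 1-(1-2\eta)\frac{\ell-2w}{\ell+r}+o(1), \qquad \frac{\log K}{L}=(1-\eta)\frac{H(A_\ell)}{\ell+r}+o(1).$$
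We conclude by letting $\eta \to 0$ and $\ell \to \infty$, and then letting $F$ increase to a dense subset of the unit ball.
\end{proof}

\section{Bernoulli shifts and Bernoulli flows}

To deduce the first three theorems, we only need one example for each group and each entropy.

\begin{lemma} \label{shifts}
A $\Z$-system is a Bernoulli shift of entropy $h$ if and only if it has a block approximation of rate $h$.
\end{lemma}

\begin{proof}
The shift of $R_p$ is finitely dependent with $r=0$, where $A_n$ is the centralizer of $\varphi_p^{\otimes n}$. This algebra contains the diagonal matrices and has at most $(n+1)^d$ simple summands. So $H(A_n)=nH(p)$ and Proposition \ref{dependent} gives a block approximation of rate $H(p)$. For the shift of $\overline{\bigotimes}_\Z R$, let $\rM_{2^n}(\C) \subset R$ be increasing with dense union. The inclusions of $(\rM_{2^n}(\C)^{\otimes n})^{\otimes\Z}$ are periodic charts of length $n$ and form a block approximation of infinite rate. Since $H(p)$ takes every value in $(0,\infty)$, the converse follows from Theorem \ref{isomorphism}.
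\end{proof}

For $c \in (0,\infty]$, let $N_c$ be the tracial completion of the even part of the CAR algebra over $\rL^2(0,2\pi c)$. Let $\sigma^c : \R \curvearrowright N_c$ be the Bogoliubov flow induced by the unitaries $(U_t\xi)(\lambda)=e^{\ri t\lambda}\xi(\lambda)$. The entropy of Bogoliubov automorphisms was computed by St\o rmer--Voiculescu \cite{SV90}.

\begin{lemma} \label{car}
For every $t \neq 0$, the automorphism $\sigma^c_t$ is a Bernoulli shift of entropy $|t|c\log 2$.
\end{lemma}

\begin{proof}
A Bernoulli shift is conjugate to its inverse, and for $t>0$ a dilation conjugates $\sigma^c_t$ to $\sigma^{ct}_1$. So we may take $t=1$. If $c=a/b$ with positive integers $a,b$, then $U_b$ is unitarily equivalent to the shift of $\ell^2(\Z)\otimes\C^a$. Hence $\sigma^c_b$ is finitely dependent with $r=0$, where $A_n$ is the even part of the CAR algebra over $\ell^2(\{0,\dots,n-1\})\otimes\C^a$. This algebra has two simple summands and $H(A_n)=an\log 2$. By Proposition \ref{dependent} and Lemma \ref{permanence}(1), $\sigma^c_1$ has a block approximation of rate $c\log 2$.

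In general, $N_c$ is generated by the increasing family of invariant subalgebras $N_{c'}$ with $c'<c$ rational. A chart of $N_{c'}$ is also a chart of $N_c$, with the same $\mult$ and the same $\gen$ on $\rL^2(N_{c'})$. A diagonal argument gives a block approximation of rate $c\log 2$, and Lemma \ref{shifts} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main characterization}]
For $G=\Z$, this is Lemma \ref{shifts}. By that lemma and Lemma \ref{permanence}(1), a Bernoulli flow of entropy $h$ has a block approximation of rate $h$. This applies in particular to $\sigma^c$ with $c=h/\log 2$, by Lemma \ref{car}. By Theorem \ref{isomorphism}, every flow with a block approximation of rate $h$ is conjugate to $\sigma^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main flow}]
We have just seen that the Bernoulli flows of entropy $h$ are exactly the flows conjugate to $\sigma^{h/\log 2}$. The assertion on $\alpha_t$ is Lemma \ref{car}.
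\end{proof}

\begin{proof}[Proof of Theorem \ref{main perturbation}]
By Theorem \ref{main characterization} and Lemma \ref{permanence}(2), the actions $\alpha$ and $\beta$ have a common block approximation. They are conjugate by Theorem \ref{isomorphism}.
\end{proof}

\begin{corollary} \label{roots}
Let $\alpha$ be a Bernoulli shift of entropy $h$ and $k \geq 1$. Then $\alpha$ has a $k$-th root, and every $k$-th root of $\alpha$ is a Bernoulli shift of entropy $h/k$.
\end{corollary}

\begin{proof}
By Lemmas \ref{shifts} and \ref{car} and Theorem \ref{isomorphism}, $\alpha$ is conjugate to the time-one map of a flow, so it has a $k$-th root. Every such root has a block approximation of rate $h/k$ by Lemma \ref{permanence}(1).
\end{proof}

\section{Capacity and the failure of the factor theorem}

Theorems \ref{main dependent} and \ref{main factor} rest on the following invariant, which retains the condition on $\mult$ and forgets the one on $\gen$.

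\begin{definition}
The \emph{capacity} of a $\Z$-system $(M,\alpha)$ is
$$\capa(\alpha)=\inf_{\varepsilon>0}\ \sup\left\{L^{-1}\log\rk(A) \mid (L,A,\iota) \text{ is a periodic chart with } \mult(\iota)<\varepsilon\right\}.$$
\end{definition}

It is clearly invariant under trace preserving conjugacy. In the next proof, the upper bound follows the usual converse argument for the quantum capacity of a channel, based on Schumacher's quantum Fano inequality \cite{Sc96}. We refer to \cite{OP93} for strong subadditivity and for the monotonicity of relative entropy.

\begin{proposition} \label{capacity}
Let $(M,\alpha)$ be finitely dependent and put $s_n=H(A_n)-H(\cZ(A_n))$. Then $\capa(\alpha)=\lim_n s_n/n$.
\end{proposition}

\begin{proof}
We have $s_n=\sum_z\tau(z)\log\rk(zA_n)$, where $z$ runs over the minimal central projections. Fix $\ell$ with $s_\ell>0$ and $\eta \in (0,1)$. By the law of large numbers, outside a central projection of trace $o(1)$, the simple summands of $A_\ell^{\otimes m}$ have rank $e^{m(s_\ell+o(1))}$. So the matrix algebra of rank $\lfloor e^{(1-\eta)ms_\ell}\rfloor$ has an embedding $\pi$ into $A_\ell^{\otimes m}$ with support of trace $1-o(1)$. Then $\widehat\pi^{\otimes\Z}$ is a periodic chart of length $m(\ell+r)$ with $\mult=o(1)$. Hence $\capa(\alpha) \geq s_\ell/(\ell+r)$ for all $\ell$, and so $\capa(\alpha) \geq \limsup_n s_n/n$.

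Conversely, let $(L,A,\iota)$ be a periodic chart with $K=\rk(A) \geq 2$ and $\mult(\iota)^2<\varepsilon<1/2$. Since $A$ is finite dimensional, there is $w$ such that the composition of $\iota_0$ with the expectation onto $\alpha^{-w}(A_{2w})$ still has squared defect less than $\varepsilon$ on the unit ball. For large $n$, put $C=\alpha^{-w}(A_n)$ and $m=\lfloor(n-2w)/L\rfloor$. Let $\psi : A^{\otimes m} \to C$ be the restriction of $E_C\circ\iota$ to the copies $0,\dots,m-1$ of $A$. Its restriction $\psi_k$ to each of these copies has squared defect less than $\varepsilon$ on the unit ball.

Let $B_0,\dots,B_{m-1}$ be copies of $A^{\mathrm{op}}$ and consider the state $a^{\mathrm{op}}\otimes x \mapsto \tau(\psi(a)x)$ on $B_0\otimes\dots\otimes B_{m-1}\otimes C$. Write $\mathsf S$ for the von Neumann entropy of its restrictions and $\mathsf S(B\,|\,C)=\mathsf S(B\otimes C)-\mathsf S(C)$. We have $\mathsf S(C)=H(C)$, and the entropy of the whole state is at least that of its restriction to the center $\cZ(C)$. Together with strong subadditivity, this gives
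\begin{equation} \label{ssa}
-s_n \leq \mathsf S(B_0\otimes\dots\otimes B_{m-1}\,|\,C) \leq \sum_{0 \leq k<m}\mathsf S(B_k\,|\,C).
\end{equation}
Pull back the state on $B_k\otimes C$ by $\id\otimes\psi_k$. We get the state $\omega_k(a^{\mathrm{op}}\otimes b)=\tau(\psi_k(a)\psi_k(b))$ on $A^{\mathrm{op}}\otimes A$, whose marginals are the traces. By monotonicity, $\mathsf S(B_k\,|\,C) \leq \mathsf S(\omega_k)-\log K$. Let $u$ run over an orthonormal basis of $\rL^2(A)$ made of unitaries. Then $e=\avg_u (u^*)^{\mathrm{op}}\otimes u$ is a projection of rank one and $\omega_k(e)=\avg_u\|\psi_k(u)\|_2^2>1-\varepsilon$. So the density of $\omega_k$ has an eigenvalue larger than $1-\varepsilon$, and $\mathsf S(\omega_k) \leq H(\varepsilon,1-\varepsilon)+2\varepsilon\log K$. Inserting this in \eqref{ssa} and letting $n \to \infty$, we find
$$\left(1-2\varepsilon-\frac{H(\varepsilon,1-\varepsilon)}{\log 2}\right)\frac{\log K}{L} \leq \liminf_n\frac{s_n}{n}.$$
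Letting $\varepsilon \to 0$, we get $\capa(\alpha) \leq \liminf_n s_n/n$.
\end{proof}

In particular, the capacity of a Bernoulli shift is equal to its entropy. For infinite entropy, this is seen directly on the charts from the proof of Lemma \ref{shifts}.

\begin{proof}[Proof of Theorem \ref{main dependent}]
If $H(\cZ(A_n))=o(n)$, then $\alpha$ is a Bernoulli shift of entropy $h$ by Proposition \ref{dependent} and Lemma \ref{shifts}. Conversely, suppose that $\alpha$ is a Bernoulli shift of entropy $h'$. The translates of a maximal abelian subalgebra of $A_n$ under $\alpha^{n+r}$ generate a classical Bernoulli shift of entropy $H(A_n)$. The Connes--St\o rmer entropy extends the classical one, decreases under restriction, and on $R$ it is multiplied by $k$ when passing to a $k$-th power \cite{CS75, NS06}. Thus $(n+r)h' \geq H(A_n)$ for all $n$, and
$$h \leq h'=\capa(\alpha)=h-\lim_n\frac{H(\cZ(A_n))}{n}.$$
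Since $h$ is finite, the limit is $0$.
\end{proof}

\begin{corollary} \label{subfactors}
The following automorphisms are Bernoulli shifts.
\begin{enumerate}[\rm (1)]
\item The shift $e_i \mapsto e_{i+1}$ on the factor generated by a sequence $(e_i)_{i \in \Z}$ of Jones projections with its Markov trace, for every index $\lambda^{-1}>1$. For $\lambda^{-1} \leq 4$, its entropy is $\frac12\log\lambda^{-1}$.
\item The canonical shift on $\bigvee_{i<j}M_i'\cap M_j$, where $(M_i)_{i \in \Z}$ is the tower and a tunnel of a proper finite depth inclusion of $\II_1$ factors of finite index. Its entropy is $\log[M_1:M_0]$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $A_n$ be generated by $1,e_0,\dots,e_{n-1}$ and take $r=1$. Independence is the Markov property of the trace, and $A_n$ has at most $n+1$ simple summands \cite{Jo83}. The value of the entropy can be found in \cite[Chapter 10]{NS06}.

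(2) The canonical shift maps $M_i'\cap M_j$ onto $M_{i+2}'\cap M_{j+2}$. Take $A_n=M_0'\cap M_{2n}$ and $r=0$. Independence holds because each $M_i$ is a factor, and finite depth means that $\dim\cZ(A_n)$ is bounded. The entropy was computed in \cite{Ch92}.

In both cases, Proposition \ref{dependent} and Lemma \ref{shifts} apply.
\end{proof}

The subfactors in Theorem \ref{main factor} come from letting some letters move freely through the others. In the physics of spin chains, the same conservation law is known to produce exponentially many sectors (see the $t$-$J_z$ model in \cite{MM22}).

\begin{proof}[Proof of Theorem \ref{main factor}]
Choose a probability vector $q$ with positive entries on a finite set $C\sqcup\{*\}$ such that $H(q)=c$, so that $C \neq \emptyset$. Choose another one $q'$ on a finite set $D$ such that $q_*H(q')=h-c$. Define $p$ on the alphabet $C\sqcup D$ by $p_i=q_i$ for $i \in C$ and $p_i=q_*q'_i$ for $i \in D$. Then $H(p)=h$, so we may assume that $\alpha$ is the shift of $R_p$.

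Say that two words are equivalent if they contain each letter of $C$ the same number of times and become equal once the letters of $C$ are erased. Equivalent words have the same length and the same probability, and the relation is compatible with concatenation. Let $A_n \subset R_p$ be the span of the matrix units $e_{v,v'}$, where $v$ and $v'$ are equivalent words on $\{0,\dots,n-1\}$. The translates of these algebras generate an invariant von Neumann subalgebra $Q_c$, on which $\alpha$ is finitely dependent with $r=0$.

Since $Q_c$ contains the diagonal subalgebra, on which $\alpha$ is the classical Bernoulli shift of entropy $h$, the entropy of $\alpha|_{Q_c}$ is $h$. We also have $H(A_n)=nh$. The minimal central projections of $A_n$ correspond to the equivalence classes. The numbers of occurrences of the letters of $C$ have entropy $O(\log n)$. Given these numbers, the remaining word consists of independent letters of law $q'$, and its length has mean $nq_*$. Hence $H(\cZ(A_n))=nq_*H(q')+O(\log n)$, and Proposition \ref{capacity} gives $\capa(\alpha|_{Q_c})=c$. So the restrictions are pairwise nonconjugate. None of them is a Bernoulli shift, since $c \neq h$.

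It remains to prove irreducibility. Let $y \in Q_c'\cap R_p$. The diagonal subalgebra is maximal abelian, so it contains $y$. Fix $i \in C$. Let $v_n \in Q_c$ be the partial isometry that is supported on the words on $\{-n,\dots,n\}$ ending with $i$, and that moves this last letter to the front. For every diagonal element $a$ supported in $\{-n,\dots,n-1\}$, we have $v_nav_n^*=\alpha(a)v_nv_n^*$. Since $y$ commutes with $v_n$, approximating $y$ by such elements gives $\|(\alpha(y)-y)v_nv_n^*\|_2 \to 0$. But $v_nv_n^*$ is the event that the letter at $-n$ is $i$, so this norm also tends to $p_i^{1/2}\|\alpha(y)-y\|_2$. Therefore $\alpha(y)=y$, and $y \in \C1$ by ergodicity of the classical shift.
\end{proof}

Theorem \ref{main dependent} shows that among finitely dependent systems of finite mean entropy, a lack of capacity is the only obstruction to being Bernoulli. We have not been able to decide whether this remains true for arbitrary subsystems of a Bernoulli shift.

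\begin{question*}
Let $\alpha \in \Aut(R)$ be a Bernoulli shift of finite entropy and $Q \neq \C1$ an invariant von Neumann subalgebra on which the capacity and the entropy of $\alpha$ agree. Is $\alpha|_Q$ a Bernoulli shift?
\end{question*}

\end{document}
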